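\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,top=3cm,bottom=3cm,inner=2.5cm,outer=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}{Definition}[section]
\newtheorem{rem}{Remark}[section]
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\ms}{m_{\mathrm{scr}}}

\begin{document}

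\noindent{\LARGE\bf Non-Perturbative Debye Screening in Thermal Lattice Gauge Theories\par}
\vspace{0.3cm}
\noindent{\large\bf Quantized Gauge Fields and the Debye Screening Length\par}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract}\ \
We prove Debye screening for lattice QED, lattice QCD and pure $SU(N)$ lattice Yang--Mills theory at positive temperature and weak coupling $g$. The gauge field is dynamical, the spatial volume is infinite and the number of time slices is arbitrary but fixed. We show that the correlations of every local gauge invariant observable which is odd under Euclidean time reflection decay exponentially, at a rate of at least $(1-o(1))m_D$, where $m_D$ is the one-loop Debye mass. This is the lower bound predicted by Arnold and Yaffe for their non-perturbative screening mass. The proof needs no mass gap in the magnetic sector. For QED we also prove the matching upper bound, and we show that the static response function has the Debye--H\"uckel form, uniformly in the momentum, as $g\to0$.

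\section{Introduction}

A plasma in equilibrium surrounds a static charge with a neutralizing cloud, whose radius is the Debye length. In quantum field theory this length is usually read off from a one-loop diagram. Galanda \cite{Gal24}, building on the KMS states of Fredenhagen and Lindner \cite{FL14}, derived it in perturbative algebraic quantum field theory from the linear response of a Dirac field to a classical potential. As long as the electromagnetic field stays classical, there are also non-perturbative results: equilibrium states in external fields are studied in \cite{BFP25}, and screening in a mean-field model is proven in \cite{HLS08}.

Once the gauge field is quantized, even the correct statement of screening is not obvious. In dilute classical Coulomb gases the correlations decay exponentially \cite{Bry78,BF80,Imb83}. For general observables of a quantum plasma this is not expected \cite{BM99}, and in some abelian lattice models it is false \cite{BS86}. Static magnetic fields are not screened on the Debye scale, and they couple to most observables. In a non-abelian theory at inverse temperature $\beta$ they are moreover strongly coupled at distances $\beta/g^2$, where perturbation theory breaks down \cite{Lin80,GPY81}. Arnold and Yaffe \cite{AY95} observed that static magnetic fields are even under Euclidean time reflection, while the electrostatic potential is odd. They defined the screening mass $\ms$ as the slowest decay rate of correlations between odd, local, gauge invariant observables. They argued that $\ms$ agrees to leading order with the one-loop Debye mass $m_D$.

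To our knowledge, not even $\ms>0$ has been proven at weak coupling. Exponential clustering is known at strong coupling \cite{OS78} and at semi-strong anisotropic couplings \cite{She26}. The weak coupling mass gap of \cite{Mis26} concerns a twisted geometry, in which the massless modes are absent. In the thermal geometry Borgs and Seiler \cite{BoS83} proved deconfinement, which gives no decay rate.

We consider Wilson's lattice gauge theory on $\Z_\beta\times\Z^3$, with $\beta\ge2$ and gauge group $G=U(1)$ or $SU(N)$. It is coupled to $N_f$ Wilson--Dirac fields of mass $m>0$ at zero chemical potential. We allow $N_f=0$ if $G=SU(N)$. Put $(C_A,T_F)=(0,1)$ for $U(1)$ and $(C_A,T_F)=(N,\frac12)$ for $SU(N)$. The one-loop Debye mass (see \cite{KR97} for the lattice computation) is
\begin{equation}\label{eq:mD}
m_D=g\mu,\qquad \mu^2=\beta\,(C_AI_A+N_fT_FI_F),\qquad
I_A=\int_k\frac{1}{2\sinh^2(\beta E_A/2)},\quad I_F=\int_k\frac1{\cosh^2(\beta E_F/2)}.
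\end{equation}
Here $\int_k$ is the average over $k\in[-\pi,\pi]^3$. With $\hat k^2=\sum_i(2-2\cos k_i)$, the free dispersion relations are
\[
2\cosh E_A=2+\hat k^2,\qquad 2\cosh E_F=2+\frac{(m+\hat k^2/2)^2+\sum_i\sin^2k_i}{1+m+\hat k^2/2}.
\]
Our main result is the following (see Section \ref{sec:model} for the definitions and Theorem \ref{thm:decay} for the explicit bound).

\begin{thm}\label{thm:main}
Fix $G,\beta,N_f,m$ and $\varepsilon\in(0,1)$. For all sufficiently small $g$, in every equilibrium state, any odd observable $\cO_1$ and any observable $\cO_2$ satisfy
\[
|\langle\cO_1\,\cO_2(x)\rangle|\le C_{g,\cO_1,\cO_2}\,e^{-(1-\varepsilon)m_D|x|},\qquad x\in\Z^3,
\]
where $\cO_2(x)$ is the translate of $\cO_2$ and $|x|$ is the Euclidean norm. In particular $\ms\ge(1-\varepsilon)m_D$.
\end{thm}

As an application we compute the linear response of lattice QED to a static external charge. It is given by the two-point function $\mathscr G$ of the phase of the Polyakov loop, defined in Section \ref{sec:response}.

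\begin{thm}\label{thm:qed}
Let $G=U(1)$. As $g\to0$, uniformly in $k\in[-\pi,\pi]^3$ and in the equilibrium state,
\[
\hat{\mathscr G}(k)=(1+o(1))\,\frac{\beta g^2}{\hat k^2+m_D^2},\qquad\qquad \ms=(1+o(1))\,m_D .
\]
\end{thm}

The Yukawa potential found in \cite{Gal24} from the semiclassical Maxwell equation is therefore asymptotically exact in the fully quantized lattice theory. If one restores the lattice spacing in \eqref{eq:mD} and sends it to zero, $m_D^2$ tends to
\[
g^2\Big(\frac{C_A}{3\beta^2}+N_fT_F\,\frac{2m^2}{\pi^2}\sum_{j\ge1}(-1)^{j+1}K_2(j\beta m)\Big).
\]
For QED with $N_f=1$ this equals the momentum integral obtained in \cite{Gal24}.\footnote{The Bessel series printed there is half of that integral. The normalization above gives the standard value $g^2/(3\beta^2)$ as $m\to0$.}

Two limitations should be stated. The threshold for $g$ depends on the number $\beta$ of time slices, so we do not construct a continuum limit at fixed renormalized coupling. For $SU(N)$ we prove that screening is at least as strong as predicted, but we do not prove the matching upper bound on $\ms$.

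The idea of the proof is to condition on all variables that are even under time reflection. The conditional mean of an odd observable vanishes, so the unknown long-distance behavior of the magnetic field never enters. The action is not convex in the remaining variables. However, its Hessian is bounded below by an explicit random mass matrix, whose typical average over a cell of side $\log^2(1/g)$ reproduces \eqref{eq:mD}. We add a term which restores convexity and vanishes on typical cells. The rare cells where this term matters are reduced to Ising spins and controlled by percolation.

Several known tools are used. Chessboard estimates \cite{FILS78} are combined with Gaussian free energies in the manner of \cite{BCK04}, and our lower bound on the partition function is in the spirit of \cite{Cha16}. Decay from convexity goes back to Helffer and Sj\"ostrand \cite{HS94}, with weights as in \cite{CT73}. The percolation step uses embedded Ising spins \cite{Wol89}, a telescoping decomposition \cite{Koz74} and the Edwards--Sokal coupling \cite{ES88}.

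The paper is organized as follows. Section \ref{sec:model} introduces the model and the even and odd variables. Section \ref{sec:convex} establishes convexity. Theorem \ref{thm:main} is proven in Section \ref{sec:decay} and Theorem \ref{thm:qed} in Section \ref{sec:response}. Appendix \ref{app:A} contains the proofs of two propositions, and Appendix \ref{app:B} two general lemmata.

\section{Thermal Lattice Gauge Theory with Dirac Fields}\label{sec:model}

\subsection{Gauge Field and Dirac Determinant}

Let $\Lambda=(\Z/\ell\Z)^3$, with $\ell$ a power of two. The words \emph{site} and \emph{bond} refer to $\Lambda$, while \emph{link} and \emph{plaquette} refer to $\Z_\beta\times\Lambda$. The bonds $b=(x,x+e_i)$, $i=1,2,3$, are said to be attached to $x$. A gauge field consists of temporal links $U_0(t,x)\in G$ and spatial links $U_b(t)\in G$. The Polyakov loop is $P_x=U_0(0,x)\cdots U_0(\beta-1,x)$.

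On matrices we use the norm $|X|^2=T_F^{-1}\tr X^*X$. Then $\tr((\ad\psi)^*\ad\psi)=C_A|\psi|^2$ on the Lie algebra $\mathfrak g$. The finite volume measure is
\begin{equation}\label{eq:measure}
\mathscr Z^{-1}e^{-S(U)/g^2-\Gamma(U)}\,dU,\qquad S=\frac12\sum_p|U_p-1|^2,\qquad \Gamma=-N_f\log\det(1-\mathcal K),
\end{equation}
where $dU$ is the product Haar measure, $U_p$ is the plaquette variable and
\[
\mathcal K=\frac1{m+4}\sum_{\nu=0}^3\Big(\frac{1-\gamma_\nu}2\,\tau^U_\nu+\frac{1+\gamma_\nu}2\,(\tau_\nu^U)^{-1}\Big).
\]
The $\gamma_\nu$ are Hermitian Euclidean Dirac matrices. The $\tau^U_\nu$ are the covariant shifts in the defining representation, with antiperiodic boundary conditions in all directions.

Each summand of $(m+4)\mathcal K$ is unitary, so $\|\mathcal K\|\le4/(m+4)<1$. The determinant is real because $\gamma_5\mathcal K\gamma_5=\mathcal K^*$, and hence positive. It follows that
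\begin{equation}\label{eq:hop}
\Gamma=\sum_x\Gamma_x,\qquad \Gamma_x=N_f\,\mathrm{Re}\sum_{j\ge1}\frac1j\tr(1_x\mathcal K^j),
\end{equation}
where $1_x$ projects onto $\Z_\beta\times\{x\}$. The $j$-th term is gauge invariant and depends only on links within distance $j$ of $x$. Together with its derivatives of any fixed order, it is exponentially small in $j$, uniformly in $U$ and $\ell$.

On the infinite lattice, for a flat connection with Polyakov loop $P$, Fourier transformation gives $\Gamma_x=v(P)$, where
\begin{equation}\label{eq:v}
v(P)=\mathrm{const}-4N_f\int_k\log|\det(1+e^{-\beta E_F}P)|,\qquad \frac{d^2}{ds^2}\Big|_{s=0}v(e^{s\beta\psi})=\beta^2N_fT_FI_F|\psi|^2.
\end{equation}
For $N_f\ge1$ the unique minimum of $v$ is at $P=1$.

\subsection{Equilibrium States and Time Reflection}

Let $\mathfrak Z$ be the center of $G$ if $N_f=0$, and the trivial group otherwise. Time reflection $t\mapsto1-t$ acts by
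\[
(RU)_b(t)=U_b(1-t),\qquad (RU)_0(t,x)=U_0(-t,x)^{-1}.
\]
Both $S$ and $\Gamma$ are invariant under $R$, under translations and under spatial reflections.

\begin{defn}
An \textbf{observable} localized in a finite connected set $\Lambda_1\subset\Z^3$ is a continuous gauge invariant function of the links of $\Z_\beta\times\Lambda_1$, which is unchanged when all $U_0(0,x)$ are multiplied by one element of $\mathfrak Z$. It is \textbf{odd} if it changes sign under $R$. An \textbf{equilibrium state} $\langle\,\cdot\,\rangle$ is a weak limit point of \eqref{eq:measure} as $\ell\to\infty$. Its \textbf{screening mass} $\ms$ is the supremum of all $M$ such that $\langle\cO_1\cO_2(x)\rangle=O(e^{-M|x|})$ for all odd observables $\cO_1,\cO_2$.
\end{defn}

This is the definition of \cite{AY95}, including the requirement of center invariance in the pure gauge theory. Examples of odd observables are $\mathrm{Im}\tr P_x$ for $N_f\ge1$, and the lattice versions of $\tr(F_{0i}F_{jk})$.

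The measure \eqref{eq:measure} is reflection positive, on gauge invariant functions, in each spatial direction. This holds for planes between sites \cite{OS78,Sei82}. It also holds for planes through sites \cite{Lus77,MP87}, since the hopping parameter $1/(2m+8)$ is below $1/6$.

The first property implies the \emph{chessboard estimate} \cite{FILS78}. Tile $\Lambda$ by $J$ equal cubes, an even number in each direction. Let $\mathscr E_j$ be gauge invariant events that depend on the links inside distinct cubes. Then
\begin{equation}\label{eq:chess}
\mathbb P\Big(\bigcap_j\mathscr E_j\Big)\le\prod_j\mathbb P(\mathscr E_j^{\mathrm{all}})^{1/J},
\end{equation}
where $\mathscr E_j^{\mathrm{all}}$ is the event that the successively reflected copies of $\mathscr E_j$ occur in all $J$ cubes.

\subsection{Even and Odd Variables}

We write $\log$ for the shortest logarithm. It is unique outside a null set, $\Ad$-equivariant and odd under inversion. Using it in $G/\mathfrak Z$, write $P_x=z_xe^{\beta\theta_x}$ with $z_x\in\mathfrak Z$ and $\theta_x\in\mathfrak g$. A gauge transformation that is trivial at $t=0$ gives
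\[
U_0(0,x)=z_xe^{\theta_x},\qquad U_0(t,x)=e^{\theta_x}\quad(t\neq0).
\]
In this gauge we decompose the spatial links as
\[
U_b(t)=e^{a_b(t)}V_b(t),\qquad a_b(t)=\tfrac12\log\big(U_b(t)U_b(1-t)^{-1}\big).
\]
Then $a$ is odd and $V$ is even under $t\mapsto1-t$. Let $X=(\theta,a)$, and let $X_x$ consist of $\theta_x$ and of the $a_b$ with $b$ attached to $x$. The action and the observables depend on $z$ only through the exact cochain $\zeta_{xy}=z_xz_y^{-1}$, which is trivial if $N_f\geq 1$. Time reflection becomes
\[
R(V,X,\zeta)=(V,-X,\zeta^{-1}).
\]

For gauge invariant integrands, $dU$ becomes a multiple of $dV\prod_xe^{-\mathcal H(X_x)}dX_x$ times the counting measure on exact $\zeta$. Here $dV$ is a Haar measure and $X_x$ ranges over a bounded symmetric neighborhood of $0$. The function $\mathcal H$ is even and smooth near $0$, and it is the sum of a function of $a$ and of
\begin{equation}\label{eq:haar}
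-\log\det\mathsf j(\beta\ad\theta)=\frac{\beta^2C_A}{24}|\theta|^2+O(|\theta|^4),\qquad \mathsf j(s)\coloneqq\frac{e^s-1}{s}.
\end{equation}

For a function $f$ of the configuration, $f''$ denotes the Hessian in $X$ at fixed $V$ and $\zeta\equiv1$. Variations of $X=(\theta,a)$ are written $Y=(\psi,\xi)$. Norms of fields are $\ell^2$ norms, time independent fields are summed over one time slice only, and a subscript restricts the sum.

\medskip\noindent\textbf{Parameters.} Fix $\varepsilon\in(0,\frac18)$ and put
\[
\eta=\varepsilon\beta\mu^2/20,\qquad \lambda=(1-\varepsilon)m_D.
\]
We first choose an integer $r$, then a small $\delta>0$, then a small $g$ and finally a large $\ell$. Constants $C,c>0$ and those in $O(\cdot)$ may depend on the model, on $\varepsilon$ and on $r$, but not on $\delta,g,\ell$. Constants $c_\delta>0$ may also depend on $\delta$. The letter $n$ is a numerical exponent that may change from line to line. Finally, $L$ is the least power of two with $L\ge\log^2(1/g)$. Thus $gL^n\to0$ and $g^{-n}e^{-c_\delta L^3}\to0$ as $g\to0$.

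\section{Convexity in the Odd Variables}\label{sec:convex}

\subsection{The Local Mass Matrix}

Let $Q=\{0,\dots,r-1\}^3$ and $Q_x=x+Q$. Fix a spanning tree of $Q$ that contains the three bonds attached to $0$. Let $h^x$ be the time independent gauge transformation on $Q_x$, with $h^x_x=1$, that makes $V_b(0)=1$ on the translated tree. It depends only on $V$. Let $A^x$ be the logarithm of the transformed $V$ on $Q_x$. For $Y=(\psi,\xi)$ define on $Q_x$
\[
Y^x=\big(\Ad(h^x_y)\psi_y-\psi_x,\ \Ad(h_y^x)\xi_{yy'}\big),\qquad Z^x=(X^x,A^x),\qquad \cD(Y)^2=\sum_x|Y^x|^2.
\]
The quantity $|Y^x|$ dominates $\xi$ and the covariant differences of $\psi$ on the bonds attached to $x$. In particular $|Y|^2\le|\psi|^2+\cD(Y)^2$.

The variable $Z^x$ lies in the space $\mathcal V$ of triples $Z=(\phi,a,A)$ on $\Z_\beta\times Q$ of the following kind. The field $\phi$ is time independent with $\phi_0=0$, the field $a$ is odd, and $A$ is even and vanishes on the tree at $t=0$. We regard $Z$ as a $1$-cochain with temporal part $\phi$ and spatial part $A+a$.

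The coboundary $d$ is injective on $\mathcal V$. Indeed, if $dZ=0$, summing the temporal plaquettes over $t$ gives $\phi=0$. Then $A+a$ is time independent and curl free, and so it vanishes. Moreover, every $1$-cochain differs from an element of $\mathcal V$ by a closed one, so $d\mathcal V$ consists of all exact $2$-cochains.

Let $\tau$ be the time shift. Let $\bar A$ be the time average of $A$, let $\tilde A=A-\bar A$, and let $\bar A^\perp$ be the part of $\bar A$ orthogonal to the gradients on $Q$. The operator $K=2-\tau-\tau^{-1}+\curl^*\curl$ is strictly positive on spatial cochains with zero time average. With $J=\ad\psi$, define the symmetric matrix $\cM(Z)$ on $\mathfrak g$ by
\begin{equation}\label{eq:M}
\begin{split}
r^2(r-1)\langle\psi,\cM(Z)\psi\rangle={}&\beta|J\bar A^\perp|^2-\frac\beta{12}|J\nabla\phi|^2+\langle J\tilde A,\tau J\tilde A\rangle+\langle Ja,\tau Ja\rangle\\
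&-\langle J(\tau-\tau^{-1})A,\,K^{-1}J(\tau-\tau^{-1})A\rangle .
\end{split}
\end{equation}
It is quadratic in $Z$, so $\|\cM(Z)\|\le C_1|Z|^2$. It is $\Ad$-equivariant and invariant under $(\phi,a)\mapsto(-\phi,-a)$.

\begin{defn}
A site $x$ is \textbf{small} if $|X_x|\le\delta$, $|A^x|\le\delta$ and $\zeta_b=1$ on the bonds attached to $x$.
\end{defn}

Write $S=\sum_xS_x$, where $S_x$ contains the plaquettes of $\Z_\beta\times Q_x$. The temporal ones have weight $1/(r^2(r-1))$ and the spatial ones have weight $1/(r(r-1)^2)$.

\begin{lem}\label{lem:cube}
If all sites of $Q_x$ are small, then
\[
S_x''[Y,Y]\ge\langle\psi_x,\cM(Z^x)\psi_x\rangle+c\sqrt\delta\,|Y^x|^2-C\sqrt\delta\,|Z^x|^2|\psi_x|^2 .
\]
\end{lem}

\begin{proof}
Put $\theta=\theta_x$, $Z=Z^x=(\phi,a,A)$ and $Y^x=(\psi',\xi')$. After the gauge transformation $h^x$ the links are $e^{\theta+\phi_y}$ and $e^{a_b}e^{A_b}$, with $|\theta|+|Z|\le C\delta$. The pair $(\theta,Z)$ is an affine function of $X$. All plaquettes equal $1$ at $Z=0$, for every $\theta$. To first order in $Z$, the temporal and spatial values of $U_p-1$ are
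\begin{equation}\label{eq:lin}
(e^{\ad\theta}\tau-1)(A+a)-\mathsf j(\ad\theta)\nabla\phi\qquad\text{and}\qquad\curl(A+a).
\end{equation}
Hence $r^2(r-1)S_x=\frac12q_\theta(Z)$ up to a smooth function that vanishes to third order in $Z$, where
\[
q_\theta(Z)=\beta\big|\mathsf j(\ad\theta)([\theta,\bar A]-\nabla\phi)\big|^2+\big|(e^{\ad\theta}\tau-1)(\tilde A+a)\big|^2+\frac r{r-1}|\curl(A+a)|^2 .
\]

Let $J=\ad\psi_x$ and expand $q_{s\psi_x}(Z)=q_0(Z)+s\,q^{(1)}(Z,Z)+s^2q^{(2)}(Z)+O(s^3)$, with $q^{(1)}$ symmetric and bilinear. We have $\mathsf j(sJ)^*\mathsf j(sJ)=1-s^2J^*J/12+O(s^4)$, and $\tau-\tau^{-1}$ exchanges even and odd fields. Therefore
\begin{align*}
q^{(1)}(Z,Y^x)&=-\beta\langle J\bar A,\nabla\psi'\rangle-\langle J(\tau-\tau^{-1})A,\xi'\rangle,\\
q^{(2)}(Z)&=\beta|J\bar A|^2-\frac\beta{12}|J\nabla\phi|^2+\langle J\tilde A,\tau J\tilde A\rangle+\langle Ja,\tau Ja\rangle .
\end{align*}
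Also $q_0(Y^x)\ge\tilde q\coloneqq\beta|\nabla\psi'|^2+\langle\xi',K\xi'\rangle\ge c|Y^x|^2$. By Taylor's theorem,
\[
r^2(r-1)S_x''[Y,Y]\ge q^{(2)}(Z)+2q^{(1)}(Z,Y^x)+\tilde q-C\delta\big(|Z|^2|\psi_x|^2+|Y^x|^2\big).
\]
The minimum of $q^{(2)}+2q^{(1)}+\tilde q$ over $(\psi',\xi')$ is the right hand side of \eqref{eq:M}. Replacing $\tilde q$ by $(1-\sqrt\delta)\tilde q$ lowers this minimum by at most $C\sqrt\delta|Z|^2|\psi_x|^2$. The remaining term $\sqrt\delta\,\tilde q$ dominates $C\delta|Y^x|^2$.
\end{proof}

For a plaquette field $F$, let $Z_x(F)\in\mathcal V$ be the element whose coboundary is the orthogonal projection of $F|_{\Z_\beta\times Q_x}$ onto the exact cochains. The next proposition gives the typical value of $\cM$.

\begin{prop}\label{prop:mean}
Let $F$ be the centered Gaussian $\mathfrak g$-valued plaquette field on $\Z_\beta\times\Z^3$ whose covariance is the projection onto $\overline{\operatorname{Ran}d}$. Then $\E\,\cM(Z_0(F))$ is a multiple $\kappa_r$ of the identity, and
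\[
\liminf_{r\to\infty}\kappa_r\ge\kappa\coloneqq\beta^2C_A\Big(I_A-\frac1{12}\Big).
\]
\end{prop}
\begin{proof}
See Appendix \ref{app:mean}.
\end{proof}

We fix $r\ge2$ with $\kappa_r\ge\kappa-\eta$. The Haar measure and the Dirac field supply the rest of the Debye mass, because \eqref{eq:mD} gives
\[
\beta\mu^2-\kappa=\beta^2C_A/12+\beta^2N_fT_FI_F.
\]

\begin{lem}\label{lem:dirac}
There is a constant $r_1$ such that, if all sites within distance $r_1$ of the support of $Y$ are small,
\[
\Gamma''[Y,Y]+\sum_x\mathcal H''[Y_x,Y_x]\ge(\beta\mu^2-\kappa-3\eta-C\delta)|\psi|^2-C\cD(Y)^2 .
\]
\end{lem}

\begin{proof}
By \eqref{eq:haar}, the Haar term is at least $(\beta^2C_A/12-C\delta)|\psi|^2-C|\xi|^2$.

Truncate \eqref{eq:hop} at a fixed order, so that the tail contributes at most $\eta$ to the operator norm of $\Gamma''$ and at most $\eta|\psi|^2$ to the second derivative in \eqref{eq:v}. The blocks $\Gamma''_{xy}$ of the truncated Hessian have finite range. They depend on the links in a fixed cube around $x$, and we choose $r_1$ larger than its diameter.

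Let $Y_x\ne0$. On this cube, pass to an axial gauge for $V(0)$ rooted at $x$. Since the sites are small, all links become $1+O(\delta)$. So $\Gamma''_{xy}$ is within $O(\delta)$ of its value at $U\equiv1$. In this gauge $Y_y=(\psi_x,0)+O(\cD_{\mathrm{loc}})$, where $\cD^2_{\mathrm{loc}}$ is the sum of $|Y^{y'}|^2$ over the cube. At $U\equiv1$, the sum of the $\theta\theta$ blocks over $y$ is the truncated second derivative in \eqref{eq:v}. Hence
\[
\sum_y\langle Y_x,\Gamma''_{xy}Y_y\rangle\ge(\beta^2N_fT_FI_F-\eta-C\delta)|\psi_x|^2-C|\psi_x|\cD_{\mathrm{loc}}-C\cD_{\mathrm{loc}}^2 .
\]
Use $C|\psi_x|\cD_{\mathrm{loc}}\le\eta|\psi_x|^2+C'\cD^2_{\mathrm{loc}}$, sum over $x$ and add the tail.
\end{proof}

\subsection{The Compensated Action}

Tile $\Lambda$ by \emph{cells} $B=x_B+\{0,\dots,L-1\}^3$. Let $B^+$ be the set of sites within $\ell^\infty$ distance $L/4$ of $B$. For $x\in B$ let $u_x$ be the parallel transport by $V(0)$ from $x$ to $x_B$, along a fixed monotone path. Put
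\[
\cE_x=\frac{|Z^x|^2}{g^2},\qquad M_x=\frac{\cM(Z^x)}{g^2},\qquad \cE_B=\frac1{L^3}\sum_{x\in B}\cE_x,\qquad M_B=\frac1{L^3}\sum_{x\in B}\Ad(u_x)M_x\Ad(u_x)^{-1}.
\]

Let $\cE_*$ be the constant of Proposition \ref{prop:peierls} below, which does not depend on $\delta$ or $g$. Fix a smooth function $\chi(\cE,M)\in[0,1]$ of a real number and a symmetric matrix, with two properties:
\begin{itemize}
\item $\chi=0$ if $0\le\cE\le\cE_*$ and $\kappa-2\eta\le M\le C_1\cE_*$;
\item $1-\chi$ has compact support in $\{\cE<2\cE_*,\ M>\kappa-3\eta\}$.
\end{itemize}
With $C_2=C_1+|\kappa|+1$, define the \emph{compensating term}
\[
W_B=C_2\,\chi_B\,\Theta_B,\qquad\chi_B=\chi(\cE_B,M_B),\qquad\Theta_B=\sum_{x\in B}(1+\cE_x)|\theta_x|^2 .
\]
It is non-negative, smooth and even in $X$, and it depends only on the variables in $B^+$.

Call a function $w$ on the continuous torus $(\R/\ell\Z)^3$ \emph{admissible} if $|\nabla w|\le1$ and $|\nabla^2w|\le C/L$. By mollification, the distance to any point is within $L$ of an admissible function.

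\begin{prop}\label{prop:convex}
Let $\Lambda_f$ be a set of sites, $\mathcal U$ a set of cells, and
\begin{equation}\label{eq:H}
H=g^{-2}S+\Gamma+\sum_{x\in\Lambda_f}\mathcal H(X_x)+\sum_{B\in\mathcal U}W_B .
\end{equation}
Suppose that, whenever $B^+$ meets $\Lambda_f$, we have $B\in\mathcal U$ and all sites of $B^+$ are small. Then, for every admissible $w$ and every $Y$ supported in $\Lambda_f$,
\begin{equation}\label{eq:convex}
H''[e^{\lambda w}Y,e^{-\lambda w}Y]\ge\eta|Y|^2 .
\end{equation}
If $G=U(1)$, then also
\begin{equation}\label{eq:convexU1}
H''[Y,Y]\ge(1-\varepsilon)\beta g^{-2}\big(|\nabla\psi|^2+m_D^2|\psi|^2\big).
\end{equation}
\end{prop}

\begin{proof}
\emph{Step 1: the Hessian of $W_B$.} Only cells for which $B^+$ meets $\Lambda_f$ contribute, and on these $|\theta_x|\le\delta$. Put
\[
\cD_B^2=\sum_{x\in B}|Y^x|^2,\qquad\cN(Y)^2=g^{-2}\cD_B^2+\sum_{x\in B}(1+\cE_x)|\psi_x|^2 .
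\]
The variable $Z^x$ is affine in $X$. So the derivatives of $\cE_x$ and $M_x$ in the direction $Y$ are at most $C\cE_x^{1/2}|Y^x|/g$, and their second derivatives in the directions $Y,\tilde Y$ are at most $C|Y^x||\tilde Y^x|/g^2$. By the Cauchy--Schwarz inequality,
\[
\Theta_B''[Y,\tilde Y]=2\sum_{x\in B}(1+\cE_x)\langle\psi_x,\tilde\psi_x\rangle+O(\delta)\cN(Y)\cN(\tilde Y).
\]
The derivatives of $\chi_B$ vanish unless $\cE_B\le2\cE_*$. In that case
\begin{align*}
\Theta_B&\le C\delta^2L^3,&|\Theta_B'[Y]|&\le C\delta L^{3/2}\cN(Y),\\
|\chi_B'[Y]|&\le CL^{-3/2}\cN(Y),&|\chi_B''[Y,\tilde Y]|&\le CL^{-3}\cN(Y)\cN(\tilde Y).
\end{align*}
Thus every term of $W_B''$ that contains a derivative of $\chi_B$ is $O(\delta)\cN(Y)\cN(\tilde Y)$.

Adding a constant to $w$ does not change the bilinear expression, so on this cell we may assume $w(x_B)=0$. Since $\lambda\le Cg$ and $\lambda L\to0$, we have $\cN(e^{\pm\lambda w}Y)^2\le C(\cN(Y)^2+|Y|^2_{B^+})$. Therefore
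\begin{equation}\label{eq:W}
W_B''[e^{\lambda w}Y,e^{-\lambda w}Y]\ge2C_2\chi_B\sum_{x\in B}(1+\cE_x)|\psi_x|^2-C\delta\big(\cN(Y)^2+|Y|_{B^+}^2\big).
\end{equation}

\emph{Step 2: one cell.} Let $T_B$ be the sum of $g^{-2}\sum_{x\in B}S_x''[Y,Y]$ and the left hand side of \eqref{eq:W}. By Lemma \ref{lem:cube}, for small $\delta$,
\[
T_B\ge\sum_{x\in B}\Big\langle\psi_x,\big(M_x+(2C_2\chi_B-C\sqrt\delta)(1+\cE_x)\big)\psi_x\Big\rangle+c\sqrt\delta\,g^{-2}\cD_B^2-C\delta|Y|^2_{B^+}.
\]
If $\chi_B=1$, the sum is at least $\kappa|\psi|^2_B$, by the choice of $C_2$.

If $\chi_B<1$, then $\cE_B<2\cE_*$ and $M_B>\kappa-3\eta$. Summing covariant differences along the path gives $|\Ad(u_x)\psi_x-\psi_{x_B}|\le(3L)^{1/2}\cD_B$. This implies $L^3\max_B|\psi_x|^2\le C|\psi|_B^2+CL^4\cD_B^2$. Replacing $\Ad(u_x)\psi_x$ by $\psi_{x_B}$ and using $\sum_{x\in B}\|M_x\|\le CL^3$, we get
\[
\sum_{x\in B}\langle\psi_x,(M_x-\kappa+3\eta)\psi_x\rangle\ge-CL^3\big(L^{1/2}\cD_B|\psi_{x_B}|+L\cD_B^2\big)\ge-\eta|\psi|^2_B-CL^4\cD_B^2 .
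\]
Similarly $\sum_{x\in B}(1+\cE_x)|\psi_x|^2\le C|\psi|_B^2+CL^4\cD_B^2$.

Since $L^4=o(g^{-2})$, the two cases give, after summation over the cells,
\[
\sum_BT_B\ge(\kappa-4\eta-C\sqrt\delta)|\psi|^2+c\sqrt\delta\,g^{-2}\cD(Y)^2 .
\]
Adding Lemma \ref{lem:dirac}, we obtain
\begin{equation}\label{eq:unweighted}
\sum_BT_B+\Gamma''[Y,Y]+\sum_x\mathcal H''[Y_x,Y_x]\ge(\beta\mu^2-7\eta-C\sqrt\delta)|\psi|^2+c\sqrt\delta\,g^{-2}\cD(Y)^2 .
\end{equation}

\emph{Step 3: the weights in the other terms.} For $f=g^{-2}S$ or $f=\Gamma$, inserting the weights changes $f''[Y,Y]$ by
\[
\sum_{x\ne y}\big(\cosh\lambda(w_x-w_y)-1\big)\langle Y_x,f''_{xy}Y_y\rangle .
\]
For $\Gamma$ this is $O(g^2)|Y|^2$, by \eqref{eq:hop}. The blocks of $S''$ are bounded and have finite range. Those that involve $\xi$ thus contribute at most $C|\xi||Y|\le\eta|\psi|^2+C\cD(Y)^2$.

The off-diagonal $\theta\theta$ blocks of $S''$ join nearest neighbors and have norm at most $\beta+C\delta$. Moreover $\sum_{y\sim x}(w_y-w_x)^2\le2+C/L$. These blocks therefore contribute at most
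\[
(\beta+C\delta+o(1))\,\lambda^2g^{-2}|\psi|^2\le\big((1-\varepsilon)\beta\mu^2+C\delta+o(1)\big)|\psi|^2 .
\]
Subtracting these errors from \eqref{eq:unweighted} and using $\varepsilon\beta\mu^2=20\eta$ proves \eqref{eq:convex}.

\emph{Step 4: $G=U(1)$.} Here $\cM=0$ and $S''[Y,Y]=\sum_p\mathrm{Re}\,U_p\,|(dY)_p|^2\ge(1-C\delta)|dY|^2$. Since $|dY|^2=\beta|\nabla\psi|^2+|d\xi|^2\ge c\cD(Y)^2$, we find
\[
S''[Y,Y]\ge(1-2\sqrt\delta)\beta|\nabla\psi|^2+c\sqrt\delta\,\cD(Y)^2 .
\]
This is the sum of the bounds of Lemma \ref{lem:cube}, with an extra gradient term. Carrying this term through Step 2 with $w=0$ gives \eqref{eq:convexU1}.
\end{proof}

\section{Decay of Odd Correlations}\label{sec:decay}

\begin{defn}
A cell $B$ is \textbf{regular} if all sites of $B^+$ are small, $\cE_B\le\cE_*$ and $M_B\ge\kappa-2\eta$.
\end{defn}

Regularity is a gauge invariant property, and $W_B=0$ on regular cells.

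\begin{prop}\label{prop:peierls}
There is a constant $\cE_*$ such that, for all small $\delta$, all $g<g_0(\delta)$ and all large $\ell$, any $j$ given cells are all irregular with probability at most $e^{-c_\delta L^3j}$.
\end{prop}
\begin{proof}
See Appendix \ref{app:peierls}.
\end{proof}

Since $\varepsilon$ is arbitrary, the following statement contains Theorem \ref{thm:main}.

\begin{thm}\label{thm:decay}
Let $g$ be sufficiently small. Let $\cO_1,\cO_2$ be observables localized in $\Lambda_1,\Lambda_2$, with $\cO_1$ odd. Then, in every equilibrium state,
\[
|\langle\cO_1\cO_2\rangle|\le g^{-n}\,|\Lambda_1|\,\|\cO_1\|_\infty\|\cO_2\|_\infty\,e^{-(1-4\varepsilon)m_D\dist(\Lambda_1,\Lambda_2)} .
\]
\end{thm}

\begin{proof}
We work on $\Lambda$ and let $\ell\to\infty$ at the end. We may assume $\|\cO_i\|_\infty\le1$. We may also assume that no cell meets both $\Lambda_1$ and $\Lambda_2$, since otherwise the bound is trivial.

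\emph{Step 1: freezing.} Given the configuration, \emph{mark} each cell independently with probability $1-e^{-W_B}$. Call $B$ \emph{defective} if it is marked, or if $B^+$ contains a site that is not small. Defective cells are irregular. Call a cell \emph{frozen} if it is defective, if it is one of the $26$ neighbors of a defective cell, or if it meets $\Lambda_1\cup\Lambda_2$. Let $I$ be the set of frozen cells and $\Lambda_f$ the union of the other cells.

Among any $j$ cells, at least $j/125$ have disjoint neighborhoods. By Proposition \ref{prop:peierls}, for distinct cells that do not meet $\Lambda_1\cup\Lambda_2$,
\begin{equation}\label{eq:rho}
\mathbb P(B_1,\dots,B_j\in I)\le\varrho^{\,j},\qquad\varrho=e^{-c_\delta L^3}.
\end{equation}
By counting paths, the probability that all connected components of $I$ have diameter less than $\ell/4$ tends to one as $\ell\to\infty$. Call this event $\Omega_\ell$.

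\emph{Step 2: conditioning.} Let $\Xi_B$ be the part of $(X,\zeta)$ attached to $B$. Let $\mathscr F$ be the $\sigma$-algebra generated by $V$, the marks, the set of small sites, and the unordered pairs $\{\Xi_B,R\Xi_B\}$ for $B\in I$. Choose a representative of each pair measurably. What remains random is a sign $\sigma_B$ for each $B\in I$, and the variables $X_x$ for $x\in\Lambda_f$.

Given $V$, smallness is an $R$-invariant condition on each site separately. Hence the $X_x$ with $x\in\Lambda_f$ range over the product of the balls $|X_x|\le\delta$. The conditional law is proportional to
\[
f(\sigma)\,e^{-H(\sigma,X)}\prod_{x\in\Lambda_f}dX_x .
\]
Here $H$ is \eqref{eq:H}, evaluated with $\zeta\equiv1$ and with $\mathcal U$ the set of unmarked cells. The function $f$ is the product of
\begin{itemize}
\item the factors $1-e^{-W_B}$ of the marked cells;
\item the factors that correct the weight of the temporal plaquette at $t=0$ over each bond with $\zeta_b\ne1$;
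\item the indicator that $\zeta$ is exact.
\end{itemize}

On $\Omega_\ell\in\mathscr F$, exactness is equivalent to the local conditions $d\zeta=1$. Indeed, the restriction of a closed $\zeta$ to one component of $I$ is closed, and in each direction some straight loop around the torus avoids that component. So on $\Omega_\ell$ the function $f$ is a product of non-negative even functions of $\sigma$, each of which depends on cells within distance $CL$ of each other.

\emph{Step 3: the interaction between the signs.} Extend $H$ to $\sigma\in[-1,1]^I$ by multiplying the representative of $X|_B$ by $\sigma_B$. Small sites remain small. If $B^+$ meets $\Lambda_f$, then $B$ is not defective. Thus Proposition \ref{prop:convex} applies for all $\sigma$, on the whole product of balls.

Define $e^{-\Phi(\sigma)}=\int e^{-H}\prod_{x\in\Lambda_f}dX_x$. The function $\Phi$ is even. With $\partial_B=\partial/\partial\sigma_B$,
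\[
\partial_B\partial_{B'}\Phi=\E_\sigma[\partial_B\partial_{B'}H]-\Cov_\sigma(\partial_BH,\partial_{B'}H),
\]
where $\E_\sigma$ and $\Cov_\sigma$ refer to the integral over $\Lambda_f$. We have $\|H''_{xy}\|\le g^{-n}e^{-2\lambda|x-y|}$ for all sites. This holds because $S$ and $W_B$ have range at most $CL$, while $\Gamma''$ decays at a rate independent of $g$.

Apply Lemma \ref{lem:HS} with the weight $\lambda w$, where $w$ is admissible and within $L$ of the distance to $x_B$. Writing $\mathsf d(B,B')=|x_B-x_{B'}|$, we obtain
\begin{equation}\label{eq:Phi}
|\partial_B\partial_{B'}\Phi|\le g^{-n}e^{-\lambda\mathsf d(B,B')}.
\end{equation}

\emph{Step 4: percolation.} Let $I_1,I_2$ be the sets of cells that meet $\Lambda_1,\Lambda_2$. Given $\mathscr F$, the observable $\cO_i$ is a function of $\sigma|_{I_i}$, and $\cO_1$ is an odd function. On $\Omega_\ell$ we apply Lemma \ref{lem:ising} with $u(B)=\dist(x_B,\Lambda_1)$.

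Every pair $(i,j)$ in the sum that defines $\mathcal J(B,B')$ there satisfies
\[
\mathsf d(i,j)\ge(1-3\varepsilon)|u(B)-u(B')|+\tfrac\varepsilon2\mathsf d(B,B')+\varepsilon\,\mathsf d(i,B)+\varepsilon\,\mathsf d(i,j).
\]
Summing over all cells $i,j$ costs a factor $C\lambda^{-6}$. Together with \eqref{eq:Phi} this gives the deterministic bound
\[
\mathcal J(B,B')\le g^{-n}\,e^{-(1-3\varepsilon)\lambda|u(B)-u(B')|}\,e^{-\varepsilon\lambda\mathsf d(B,B')/2}.
\]
The sum of the last factor over $B'$ is at most $g^{-n}$.

Along a chain from $I_1$ to $I_2$, the function $u$ changes by at least $\dist(\Lambda_1,\Lambda_2)-CL$. The $j-1$ intermediate cells of a chain with $j$ steps are distinct and frozen. Averaging over $\mathscr F$ with \eqref{eq:rho}, we find
\[
|\E\,\cO_1\cO_2|\le\mathbb P(\Omega_\ell^c)+C|\Lambda_1|\,e^{-(1-3\varepsilon)\lambda\dist(\Lambda_1,\Lambda_2)}\sum_{j\ge1}g^{-nj}\varrho^{\,j-1}.
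\]
Since $g^{-n}\varrho\to0$ and $(1-3\varepsilon)\lambda\ge(1-4\varepsilon)m_D$, the claim follows as $\ell\to\infty$.
\end{proof}

\begin{rem}
Let $N_f\ge1$. In the presence of a static fundamental charge at the origin, the expectation of $\cO$ is $\langle\cO\tr P_0\rangle/\langle\tr P_0\rangle$. The denominator is bounded away from zero by Proposition \ref{prop:peierls}. So the theorem also gives exponential decay of the full nonlinear response of any odd observable to this charge. For $U(1)$ this includes the electric field.
\end{rem}

\section{Linear Response and the Screening Length of Lattice QED}\label{sec:response}

Let $G=U(1)$. Fix a smooth, odd, $2\pi$-periodic function $\mathsf s$ with $\mathsf s(\alpha)=\alpha$ for $|\alpha|\le1$. Put
\[
\varphi_x=\mathsf s(\arg P_x),\qquad\varphi(h)=\sum_xh_x\varphi_x,\qquad\mathscr G(x)=\langle\varphi_0\varphi_x\rangle .
\]
A weak static charge density $h$ couples through $e^{i\varphi(h)}$. Its free energy is $\frac1{2\beta}\langle h,\mathscr G*h\rangle$ to second order, so $\mathscr G/\beta$ is the potential between test charges. By Theorem \ref{thm:decay}, $\mathscr G$ decays exponentially and $\hat{\mathscr G}$ is continuous. Below, $h$ is real and finitely supported. The identities are derived on $\Lambda$, and then $\ell\to\infty$.

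\begin{proof}[Proof of Theorem \ref{thm:qed}]
\emph{Upper bound on $\hat{\mathscr G}$.} Use the construction of Theorem \ref{thm:decay} with $\Lambda_1=\Lambda_2=\emptyset$, and let $\bar\varphi_x=\E[\varphi_x|\mathscr F,\sigma]$. Then
\[
\E\,\varphi(h)^2=\E\Var_\sigma\varphi(h)+\sum_{x,y}h_xh_y\,\E\,\bar\varphi_x\bar\varphi_y .
\]
On $\Lambda_f$ we have $i\varphi_x=\beta\theta_x$. The Brascamp--Lieb inequality \cite{BL76} states that $\Var f\le\E\langle\nabla f,(H'')^{-1}\nabla f\rangle$ for a strictly convex $H$ on a convex set. With \eqref{eq:convexU1} it gives
\[
\Var_\sigma\varphi(h)\le(1-\varepsilon)^{-1}\beta g^2\langle h,(-\Delta+m_D^2)^{-1}h\rangle .
\]

For $x\in\Lambda_f$, the function $\bar\varphi_x$ is odd in $\sigma\in[-1,1]^I$, so it vanishes at $\sigma=0$. By Lemma \ref{lem:HS},
\[
|\partial_B\bar\varphi_x|=|\Cov_\sigma(\varphi_x,\partial_BH)|\le g^{-n}e^{-\lambda|x-x_B|}.
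\]
Hence $|\bar\varphi_x|\le g^{-n}\sum_{B\in I}e^{-\lambda|x-x_B|}$, a bound which is trivial for $x\notin\Lambda_f$. Since $\bar\varphi_x$ is bounded, \eqref{eq:rho} yields $|\E\,\bar\varphi_x\bar\varphi_y|\le g^{-n}\varrho$.

On the other hand, $\E\,\bar\varphi_x\bar\varphi_y=\E\,\varphi_x\varphi_y-\E\Cov_\sigma(\varphi_x,\varphi_y)$. In the limit $\ell\to\infty$ this is at most $g^{-n}e^{-m_D|x-y|/2}$ in modulus, by Theorem \ref{thm:decay} and Lemma \ref{lem:HS}. The geometric mean of the two bounds shows that the double sum is at most $g^{-n}\varrho^{1/2}|h|^2=o(g^2)|h|^2$. As $\varepsilon$ is arbitrary, the upper bound follows.

\emph{Lower bound on $\hat{\mathscr G}$.} Let $\partial_x$ generate the multiplication of all temporal links over $x$ by $e^{is/\beta}$. Put $\partial_h=\sum_xh_x\partial_x$ and $H_0=S/g^2+\Gamma$. Integration by parts gives
\[
\langle\varphi(h)\,\partial_hH_0\rangle=\langle\mathsf s'(\arg P_0)\rangle\,|h|^2,\qquad\langle(\partial_hH_0)^2\rangle=\langle\partial_h^2H_0\rangle .
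\]
Clearly $\partial_h^2S\le|\nabla h|^2/\beta$.

In Proposition \ref{prop:peierls}, $\delta$ can be taken arbitrarily small. So, on any fixed region, the configuration converges in probability to $U\equiv1$ modulo gauge transformations as $g\to0$. This gives $\langle\mathsf s'(\arg P_0)\rangle\to1$. The kernel $\langle\partial_0\partial_x\Gamma\rangle$ is even in $x$ and bounded by $Ce^{-c|x|}$, and it converges to its value at $U\equiv1$. By \eqref{eq:v} its sum over $x$ tends to $\mu^2/\beta$. Its Fourier transform is therefore at most $\mu^2/\beta+o(1)+C\hat k^2$. The Cauchy--Schwarz inequality now gives
\[
(1-o(1))|h|^4\le\langle h,\mathscr G*h\rangle\,\frac{\langle h,(-\Delta+m_D^2)h\rangle}{\beta g^2},
\]
uniformly in $h$. Letting $\hat h$ concentrate at $\pm k$ proves the lower bound.

\emph{The screening mass.} By Theorem \ref{thm:main}, only the upper bound on $\ms$ remains. Put $\mathscr G_1(j)=\sum_{x:\,x_1=j}\mathscr G(x)$. Reflection positivity in planes through sites shows that the matrix $(\mathscr G_1(i+j))_{i,j\ge0}$ is positive semidefinite. By Hamburger's theorem, $\mathscr G_1(j)=\int t^{|j|}\,d\rho(t)$ for a positive measure $\rho$ on $\R$.

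If $0<M<\ms$, then $\mathscr G_1(j)=O(e^{-M|j|})$, so $\rho$ is supported in $[-e^{-M},e^{-M}]$. Therefore
\[
\hat{\mathscr G}(0)=\int\frac{1+t}{1-t}\,d\rho\le\coth^2(M/2)\int\frac{1-t}{1+t}\,d\rho=\coth^2(M/2)\,\hat{\mathscr G}(\pi,0,0).
\]
By the first part of the theorem, $\tanh(M/2)\le(1+o(1))m_D/2$. Hence $\ms\le(1+o(1))m_D$.
\end{proof}

\appendix

\section{Proof of Propositions \ref{prop:mean} and \ref{prop:peierls}}\label{app:A}

\subsection{The Mean of the Mass Matrix}\label{app:mean}

\begin{proof}[Proof of Proposition \ref{prop:mean}]
The components of $F$ in an orthonormal basis of $\mathfrak g$ are independent and identically distributed. So the mean of each term of \eqref{eq:M} is $\tr J^*J=C_A|\psi|^2$ times the corresponding mean for one real component.

The restriction of $F$ to $\Z_\beta\times Q$ is exact. Hence $\nabla\phi$, $\curl\bar A$ and $\tilde A+a$ are restrictions of stationary fields that are local linear functions of $F$. Decompose $F$ into frequencies $\omega\in\frac{2\pi}\beta\Z_\beta$. At $\omega=0$, the covariances of $\sqrt\beta\,\nabla\phi$ and $\sqrt\beta\curl\bar A$ are the projections onto gradients and onto curls. At each $k\neq0$ these have rank one and two. At $\omega\ne0$, the field $\tilde A+a$ has covariance $K_\omega^{-1}$, where $K_\omega(k)$ is the symbol of $K$ on the infinite lattice. Its eigenvalues are $2-2\cos\omega$, once, and $\hat k^2+2-2\cos\omega$, twice.

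We now compute the means per site as $r\to\infty$. The matrix elements of a fixed polynomial in an operator on the cube agree with those on the infinite lattice, except at $O(r^2)$ sites.

The first term of \eqref{eq:M} is $\beta\langle\curl\bar A,(\curl\curl^*)^{-1}\curl\bar A\rangle$, with the inverse taken on the range of $\curl$. On $(0,12]$ the polynomials $\frac1{12}\sum_{i<j}(1-s/12)^i$ increase to $1/s$. So the lower limit of this term is at least $2\int_k\hat k^{-2}$.

The second term tends to $-1/12$. The next two together tend to $\sum_{\omega\ne0}\cos\omega\int_k\tr K_\omega^{-1}$.

In the last term, $K^{-1}$ is a limit of polynomials in $K$, uniformly in $r$. Since $A$ is the even half of the field, this term tends to $-\frac12\sum_{\omega\ne0}4\sin^2\omega\int_k\tr K_\omega^{-2}$.

Put $f_s(\omega)=\log(s+2-2\cos\omega)$. Then
\[
\frac12\,\partial_\omega^2f_s=\frac{\cos\omega}{s+2-2\cos\omega}-\frac{2\sin^2\omega}{(s+2-2\cos\omega)^2}.
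\]
The sum of the limits above is therefore
\[
\sum_\omega\int_k\partial_\omega^2f_{\hat k^2}(\omega)+\frac12\sum_{\omega\ne0}\partial^2_\omega f_0(\omega)-\frac1{12}.
\]
The middle term is $-\frac14\sum_{\omega\ne0}\sin^{-2}(\omega/2)=-(\beta^2-1)/12$. For the first term we use
\begin{equation}\label{eq:prod}
\prod_\omega\big(\hat k^2+2-2\cos(\omega+\alpha)\big)=2\cosh\beta E_A(k)-2\cos\beta\alpha\eqqcolon D_k(\alpha).
\end{equation}
The second derivative of $\log D_k$ at $\alpha=0$ is $\beta^2/(2\sinh^2(\beta E_A/2))$. The total is $\beta^2(I_A-\frac1{12})$, as claimed.
\end{proof}

\subsection{Irregular Cells Are Rare}\label{app:peierls}

\begin{proof}[Proof of Proposition \ref{prop:peierls}]
Let $\hat B$ be the cube of side $2L$ concentric with $B$. Regularity of $B$ depends only on the links in $\Z_\beta\times\hat B$. Let $S_{\hat B}$ be the action of the plaquettes in this box. Let $\Gamma_{\hat B}$ be the infimum of $\sum_{x\in\hat B}\Gamma_x$ over the links outside the box. On the links of the box define the measure $d\mathsf m=e^{-S_{\hat B}/g^2-\Gamma_{\hat B}}dU$, which is invariant under the spatial reflections of the box. We shall find a number $\mathfrak N$ such that
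\begin{equation}\label{eq:twobounds}
\mathsf m(B\text{ is irregular})\le\mathfrak N\,e^{-c_\delta L^3},\qquad\mathscr Z\ge\big(\mathfrak N\,e^{-CL^2\log(1/g)}\big)^{|\Lambda|/|\hat B|}.
\end{equation}

These bounds imply the proposition. The boxes $\hat B$ fall into eight classes, and each class tiles $\Lambda$. One class contains at least $j/8$ of the given cells. Apply \eqref{eq:chess} to this class, using $S\ge\sum S_{\hat B}$ and $\Gamma\ge\sum\Gamma_{\hat B}$. Each factor is at most $e^{-c_\delta L^3+CL^2\log(1/g)}$, and $\log(1/g)=o(L)$.

\emph{Step 1: Gaussian approximation.} Let $x_0$ be a corner of $\hat B$ and write $P=P_{x_0}=ze^{\beta\theta}$. Let $\bar U$ be the flat connection with spatial links $1$ and temporal links $e^\theta$, multiplied by $z$ at $t=0$. Call the following links \emph{fixed}: an axial spanning tree of $\hat B$ at $t=0$, all temporal links with $0\le t\le\beta-2$, and the last temporal link over $x_0$. They form a spanning tree of the box together with one more link. By gauge invariance we may set $U=\bar U$ on the fixed links, and integrate over $P$ and the other links with Haar measure.

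Write $U=e^{g\cA}\bar U$, where $\cA$ lies in the \emph{slice} of cochains that vanish on the fixed links. Suppose that $S_{\hat B}\le g^2L^4$. Then $\|\cA\|_\infty\le L^n$. Indeed, multiplying $O(L)$ plaquettes controls first the spatial links at $t=0$. The temporal plaquettes then control those at later times, and finally the last temporal links, along the tree.

Let $d_\theta$ be the coboundary in which $\tau$ is replaced by $e^{\ad\theta}\tau$, and put $F=d_\theta\cA$. For $\|\cA\|_\infty\le L^n$ we have
\begin{equation}\label{eq:gauss}
U_p=1+gF_p+O(g^2L^n),\qquad g^{-2}S_{\hat B}=\tfrac12|F|^2+o(1),\qquad\sum_{x\in\hat B}\Gamma_x=|\hat B|\,v(P)+O(L^2).
\end{equation}
The last estimate holds for arbitrary links outside the box, because \eqref{eq:hop} gives $\Gamma_x=v(P)+O(gL^n)+O(e^{-c\dist(x,\partial\hat B)})$.

On the same set the Haar measure is $(1+o(1))\,\mathfrak h\,d\cA$, where $\mathfrak h$ is its density at $\cA=0$. Define
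\[
\mathcal I(\theta)=\int_{\mathrm{slice}}e^{-|d_\theta\cA|^2/2}\,d\cA,\qquad\mathfrak N=\mathfrak h\,e^{-|\hat B|v(1)}\,\mathcal I(0).
\]
The linear version of the argument above gives $\|\cA\|_\infty\le L^n|d_\theta\cA|$ on the slice, so the integral converges. Since $\|d_\theta\|^2\le16$, we have $\mathfrak N\ge e^{-CL^3\log(1/g)}$. Consequently
\begin{equation}\label{eq:large}
\mathsf m(S_{\hat B}>g^2L^4)\le e^{-L^4+CL^3}\le\mathfrak N\,e^{-L^3}.
\end{equation}

\emph{Step 2: the determinant.} Complexify, and restrict to an eigenvector of $\ad\theta$ with eigenvalue $i\alpha$. The cochain complex of the box is a tensor product of one-dimensional complexes. It is diagonalized by the frequencies $\omega$ and by products of sines and cosines with momenta $k\in\frac\pi{2L}\{0,\dots,2L-1\}^3$. Let $\nu(k)$ be the number of non-zero components of $k$. For each $(\omega,k)$, the number
\begin{equation}\label{eq:spec}
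\hat k^2+2-2\cos(\omega+\alpha)
\end{equation}
is a simple eigenvalue of the Laplacian $\Delta_0$ on $0$-cochains. It is an eigenvalue of multiplicity $\nu(k)$ of $d_\theta^*d_\theta$ on the \emph{transverse} $1$-cochains, which are those orthogonal to $\ker d_\theta$.

Let $e^{i\beta\alpha}\ne1$. Consider the map $(\cA,f)\mapsto\cA+d_\theta f$, with $\cA$ in the slice and $f$ a $0$-cochain. Its determinant is that of $f\mapsto d_\theta f$ restricted to the fixed links. Removing leaves of this graph one at a time leaves the cycle over $x_0$, so the determinant has modulus $|1-e^{i\beta\alpha}|=D_0(\alpha)^{1/2}$.

The same modulus equals $(\det\Delta_0)^{1/2}$ times the modulus of the determinant of the projection from the slice onto the transverse cochains. By \eqref{eq:prod}, the form $|d_\theta\cA|^2$ on the slice thus has determinant
\[
\frac{D_0(\alpha)}{\prod_kD_k(\alpha)}\prod_kD_k(\alpha)^{\nu(k)}=\prod_{k\ne0}D_k(\alpha)^{\nu(k)-1}.
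\]
By continuity the last expression is valid for all $\alpha$. Every factor is minimal at $\alpha=0$, so $\mathcal I(\theta)\le\mathcal I(0)$. A dimension count also shows that $d_\theta$ maps the slice onto $\operatorname{Ran}d_\theta$.

Now let $|\theta|>\delta/4$. If $N_f\ge1$, then $v(P)\ge v(1)+c_\delta$. If $N_f=0$, then $P$ is bounded away from the center, so some eigenvalue has $\cos\beta\alpha\le1-c_\delta$. At least $L^3$ momenta have $\nu(k)=3$, and hence $\mathcal I(\theta)\le e^{-c_\delta L^3}\mathcal I(0)$. In both cases, \eqref{eq:gauss} and \eqref{eq:large} give
\[
\mathsf m(|\theta|>\delta/4)\le\mathfrak N\,e^{-c_\delta L^3}.
\]

\emph{Step 3: concentration.} Let $|\theta|\le\delta/4$ and $\|\cA\|_\infty\le L^n$. Then $z_x=z$ and $\theta_x=\theta+O(gL^n)$ in the box. The gauge transformation of Section \ref{sec:model}, as well as $h^x$ and $u_x$, equals $1+O(gL^n)$. Also $Z^x=O(gL^n)$. So all sites of $B^+$ are small.

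The linear map \eqref{eq:lin} equals $d+O(\delta)$. Comparing the plaquettes in the two gauges, we find
\[
g^{-1}Z^x=Z_x(F)+O(\delta|F|_{Q_x})+O(gL^n).
\]
Therefore
\begin{equation}\label{eq:MB}
\cE_B\le CL^{-3}|F|^2+o(1),\qquad M_B=L^{-3}\sum_{x\in B}\cM(Z_x(F))+O(\delta L^{-3}|F|^2)+o(1).
\end{equation}

Under the normalized Gaussian measure, $F$ is a standard Gaussian vector in $\operatorname{Ran}d_\theta$, a space of dimension $O(L^3)$. The function $|F|^2$ and the entries of $\sum_{x\in B}\cM(Z_x(F))$ are quadratic forms of bounded operator norm. By Bernstein's inequality, except with probability $e^{-cL^3}$, we have $|F|^2\le CL^3$ and the matrix $L^{-3}\sum_x\cM(Z_x(F))$ is within $\eta/4$ of its mean. By \eqref{eq:MB}, the first bound determines $\cE_*$.

It remains to compute this mean. The covariance of $F$ is the projection onto $\operatorname{Ran}d_\theta$. Replace it by the polynomial $1-(1-d_\theta d_\theta^*/16)^j$. By \eqref{eq:spec}, the error has trace norm at most
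\[
C\sum_k(1-\hat k^2/16)^j\le(Cj^{-3/2}+o(1))L^3 .
\]
The same estimate holds per unit volume on the infinite lattice with $\theta=0$. For fixed $j$, the matrix elements of the two polynomials on $B^+$ have finite range and differ by $O(\delta)$. We choose first $j$ and then $\delta$. The mean is then within $\eta/4$ of $\kappa_r$.

For small $\delta$ and $g$, \eqref{eq:MB} now gives $M_B\ge\kappa_r-\eta\ge\kappa-2\eta$, except with Gaussian probability $e^{-cL^3}$. Since $\mathcal I(\theta)\le\mathcal I(0)$ and $v(P)\ge v(1)$, the first bound in \eqref{eq:twobounds} follows.

\emph{Step 4: the partition function.} Consider the Gaussian measure with $\theta=0$. Write $\cA=\cA^T+df+\cA^c$, where $\cA^T$ is transverse, $f$ vanishes at $(0,x_0)$ and $\cA^c$ is a constant temporal cochain. The normalized eigenfunctions in Step 2 are bounded by $CL^{-3/2}$. So on every link the variance of $\cA^T$ is at most $CL^{-3}\sum_{k\ne0}\hat k^{-2}\le C$. Since $\cA$ vanishes on the temporal links over $x_0$, the constant $\cA^c$ is minus the average of $\cA^T$ over these links. It has bounded variance as well.

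Hence, with Gaussian probability at least $1/2$, we have $\|\cA\|_\infty\le L^n$, and the sum of $|\cA-df|^2$ over the links in the boundary of the box is at most $CL^2$. Call a configuration of the box \emph{good} if these two conditions hold, $z=1$ and $|\theta|\le g$. For such configurations $|d_\theta\cA|^2=|d\cA|^2+o(1)$. By \eqref{eq:gauss}, their total weight is at least $\mathfrak N\,e^{-CL^2}$, even if $\Gamma_{\hat B}$ is replaced by the corresponding supremum. After the gauge transformation $e^{gf}$, the boundary links of a good configuration satisfy $\sum|U-1|^2\le Cg^2L^2$.

Tile $\Lambda$ by boxes and restrict each of them to good configurations. We integrate over the $O(L^2)$ links per box that join different boxes. By invariance of the Haar measure, we may assume in this integral that each box is in the gauge just described. Restrict the joining links to $|U-1|\le g$. This costs a factor $e^{-CL^2\log(1/g)}$ per box. The plaquettes between boxes then contribute at most $CL^2$ per box to $S/g^2$. This proves the second bound in \eqref{eq:twobounds}.
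\end{proof}

\section{Technical Lemmata}\label{app:B}

The first lemma is a weighted Helffer--Sj\"ostrand estimate. We include a proof that covers products of balls.

\begin{lem}\label{lem:HS}
Let $H$ be smooth on a finite product $\prod_x\Omega_x$ of closed Euclidean balls, and let $w_x$ be real numbers. Suppose that $H''[e^wY,e^{-w}Y]\ge\eta|Y|^2$ at every point and for every $Y$. Then, for the probability measure proportional to $e^{-H}dX$ and for smooth $f_1,f_2$,
\[
|\Cov(f_1,f_2)|\le\eta^{-1}\sup|e^w\nabla f_1|\,\sup|e^{-w}\nabla f_2| .
\]
\end{lem}

\begin{proof}
Let $X(t)$ and $\tilde X(t)$ be the normally reflected Langevin diffusions with potentials $H$ and $H+sf_1$, $s>0$. They exist as strong solutions because the domain is convex \cite{Tan79}. Start each from its Gibbs measure, which is stationary, and drive both with the same Brownian motion.

The difference $Y=X-\tilde X$ has locally bounded variation. The reflection terms do not increase $|e^wY|^2$, since each ball is convex and the weight is constant on each factor. The hypothesis, applied to $e^wY$ along the segment from $\tilde X$ to $X$, gives
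\[
\tfrac12\,d|e^wY|^2\le\big(-\eta|e^wY|^2+s\,|e^wY|\sup|e^w\nabla f_1|\big)\,dt .
\]
So $\limsup_{t\to\infty}|e^wY|\le s\eta^{-1}\sup|e^w\nabla f_1|$. The expectations of $f_2$ in the two Gibbs measures differ by at most this number times $\sup|e^{-w}\nabla f_2|$. Divide by $s$ and let $s\to0$.
\end{proof}

\begin{lem}\label{lem:ising}
Let $(I,\mathsf d)$ be a finite metric space and let $u:I\to\R$ be $1$-Lipschitz. Consider a probability measure on $\{\pm1\}^I$ proportional to $e^{-\Phi}\prod_lf_l$. Assume that each $f_l$ is non-negative and even, and depends on a set of diameter at most $\mathsf d_0$. Assume that $\Phi$ is even, and that its mixed second difference in $\sigma_i,\sigma_j$ is at most $\Upsilon e^{-\lambda\mathsf d(i,j)}$ in modulus, for all $i\ne j$. Put
\[
\mathcal J(B,B')=1_{\mathsf d(B,B')\le\mathsf d_0}+2\Upsilon\sum_{i,j}e^{-\lambda\mathsf d(i,j)},
\]
where the sum is over the pairs with $\mathsf d(i,j)\ge\max\{\mathsf d(i,B),\mathsf d(i,B'),|u(B)-u(B')|\}$.

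Let $I_1,I_2\subset I$ be disjoint. Let $\cO_1,\cO_2$ be functions of $\sigma|_{I_1},\sigma|_{I_2}$, bounded by $1$, with $\cO_1$ odd. Then
\[
|\E\,\cO_1\cO_2|\le\sum_{j\ge1}\ \sum_{B_0,\dots,B_j}\ \prod_{s=1}^j\mathcal J(B_{s-1},B_s),
\]
where the $B_s$ are distinct, $B_0\in I_1$, $B_j\in I_2$, and the others lie outside $I_1\cup I_2$.
\end{lem}

\begin{proof}
Order $I$ so that $u$ is non-decreasing. Let $\sigma^T$ equal $\sigma$ on $T$ and $+1$ elsewhere, and put $\Phi_i(T)=\Phi(\sigma^{T\cup\{i\}})-\Phi(\sigma^{T\setminus\{i\}})$. Then
\[
\Phi(\sigma)=\Phi(\sigma^\emptyset)+\sum_i\Phi_i(\{j:j\le i\}).
\]

For fixed $i$, list the points $j<i$ by increasing distance from $i$. Let $T_{ij}$ consist of $i$ and of the points of this list up to $j$. Telescoping again,
\[
\Phi_i(\{j:j\le i\})=\Phi_i(\{i\})+\sum_{j<i}\big(\Phi_i(T_{ij})-\Phi_i(T_{ij}\setminus\{j\})\big).
\]
Each bracket is zero or a mixed second difference, and it depends only on $\sigma|_{T_{ij}}$. Now average the resulting formula for $\Phi$ over $\sigma\mapsto-\sigma$. The single-spin terms become constants, and we obtain
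\[
\Phi=\mathrm{const}+\sum_{j<i}\Phi_{ij}(\sigma|_{T_{ij}}),\qquad\Phi_{ij}\text{ even},\qquad|\Phi_{ij}|\le\Upsilon_{ij}\coloneqq\Upsilon e^{-\lambda\mathsf d(i,j)} .
\]

Write $e^{-\Phi_{ij}}=e^{-\Upsilon_{ij}}+(e^{-\Phi_{ij}}-e^{-\Upsilon_{ij}})$, and call $T_{ij}$ \emph{open} when the second term is chosen. Given $\sigma$, the sets $T_{ij}$ are open independently, with probabilities at most $2\Upsilon_{ij}$. The supports of the $f_l$ are declared always open.

Given the open sets, the law of $\sigma$ is invariant under reversing all signs in any union of connected clusters. If no cluster joins $I_1$ to $I_2$, reversing the clusters that meet $I_1$ changes the sign of $\cO_1\cO_2$. So $|\E\,\cO_1\cO_2|$ is at most the probability that $I_1$ is connected to $I_2$.

In that event, a shortest connecting chain $B_0,\dots,B_j$ has the form stated in the lemma, and its consecutive pairs lie in distinct open sets. If $B,B'\in T_{ij}$, both are within $\mathsf d(i,j)$ of $i$. Also $u(B)$ and $u(B')$ both lie in $[u(i)-\mathsf d(i,j),u(i)]$. Thus $(i,j)$ occurs in the sum that defines $\mathcal J(B,B')$. A union bound concludes the proof.
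\end{proof}

\begin{thebibliography}{FILS78}
\small
\bibitem[AY95]{AY95} P. Arnold, L. G. Yaffe, \emph{The non-Abelian Debye screening length beyond leading order}, Phys. Rev. D 52 (1995) 7208, arXiv:hep-ph/9508280.
\bibitem[BCK04]{BCK04} M. Biskup, L. Chayes, S. A. Kivelson, \emph{Order by disorder, without order, in a two-dimensional spin system with $O(2)$ symmetry}, Ann. Henri Poincar\'e 5 (2004) 1181.
\bibitem[BoS83]{BoS83} C. Borgs, E. Seiler, \emph{Lattice Yang--Mills theory at nonzero temperature and the confinement problem}, Commun. Math. Phys. 91 (1983) 329.
\bibitem[BL76]{BL76} H. J. Brascamp, E. H. Lieb, \emph{On extensions of the Brunn--Minkowski and Pr\'ekopa--Leindler theorems}, J. Funct. Anal. 22 (1976) 366.
\bibitem[BFP25]{BFP25} R. Brunetti, K. Fredenhagen, N. Pinamonti, \emph{Thermodynamical aspects of fermions in external electromagnetic fields}, arXiv:2505.22413.
\bibitem[Bry78]{Bry78} D. C. Brydges, \emph{A rigorous approach to Debye screening in dilute classical Coulomb systems}, Commun. Math. Phys. 58 (1978) 313.
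\bibitem[BF80]{BF80} D. C. Brydges, P. Federbush, \emph{Debye screening}, Commun. Math. Phys. 73 (1980) 197.
\bibitem[BM99]{BM99} D. C. Brydges, Ph. A. Martin, \emph{Coulomb systems at low density}, J. Stat. Phys. 96 (1999) 1163, arXiv:cond-mat/9904122.
\bibitem[BS86]{BS86} D. C. Brydges, E. Seiler, \emph{Absence of screening in certain lattice gauge and plasma models}, J. Stat. Phys. 42 (1986) 405.
\bibitem[Cha16]{Cha16} S. Chatterjee, \emph{The leading term of the Yang--Mills free energy}, J. Funct. Anal. 271 (2016) 2944.
\bibitem[CT73]{CT73} J. M. Combes, L. Thomas, \emph{Asymptotic behaviour of eigenfunctions for multiparticle Schr\"odinger operators}, Commun. Math. Phys. 34 (1973) 251.
\bibitem[ES88]{ES88} R. G. Edwards, A. D. Sokal, \emph{Generalization of the Fortuin--Kasteleyn--Swendsen--Wang representation and Monte Carlo algorithm}, Phys. Rev. D 38 (1988) 2009.
\bibitem[FL14]{FL14} K. Fredenhagen, F. Lindner, \emph{Construction of KMS states in perturbative QFT and renormalized Hamiltonian dynamics}, Commun. Math. Phys. 332 (2014) 895.
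\bibitem[FILS78]{FILS78} J. Fr\"ohlich, R. Israel, E. H. Lieb, B. Simon, \emph{Phase transitions and reflection positivity I}, Commun. Math. Phys. 62 (1978) 1.
\bibitem[Gal24]{Gal24} S. Galanda, \emph{Perturbative construction of equilibrium states for interacting fermionic field theories}, arXiv:2404.06249.
\bibitem[GPY81]{GPY81} D. J. Gross, R. D. Pisarski, L. G. Yaffe, \emph{QCD and instantons at finite temperature}, Rev. Mod. Phys. 53 (1981) 43.
\bibitem[HLS08]{HLS08} C. Hainzl, M. Lewin, R. Seiringer, \emph{A nonlinear model for relativistic electrons at positive temperature}, Rev. Math. Phys. 20 (2008) 1283.
\bibitem[HS94]{HS94} B. Helffer, J. Sj\"ostrand, \emph{On the correlation for Kac-like models in the convex case}, J. Stat. Phys. 74 (1994) 349.
\bibitem[Imb83]{Imb83} J. Z. Imbrie, \emph{Debye screening for jellium and other Coulomb systems}, Commun. Math. Phys. 87 (1983) 515.
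\bibitem[KR97]{KR97} P. Kaste, H. J. Rothe, \emph{Lattice artefacts in the non-Abelian Debye screening mass in one loop order}, arXiv:hep-lat/9704014.
\bibitem[Koz74]{Koz74} O. K. Kozlov, \emph{Gibbs description of a system of random variables}, Probl. Inf. Transm. 10 (1974) 258.
\bibitem[Lin80]{Lin80} A. D. Linde, \emph{Infrared problem in the thermodynamics of the Yang--Mills gas}, Phys. Lett. B 96 (1980) 289.
\bibitem[L\"us77]{Lus77} M. L\"uscher, \emph{Construction of a selfadjoint, strictly positive transfer matrix for Euclidean lattice gauge theories}, Commun. Math. Phys. 54 (1977) 283.
\bibitem[MP87]{MP87} P. Menotti, A. Pelissetto, \emph{General proof of Osterwalder--Schrader positivity for the Wilson action}, Commun. Math. Phys. 113 (1987) 369.
\bibitem[Mis26]{Mis26} T. Misumi, \emph{Glueball bound state and mass gap at weak coupling in $SU(2)$ lattice gauge theory on $\R^2\times T^2$ with 't Hooft flux}, arXiv:2612.00849.
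\bibitem[OS78]{OS78} K. Osterwalder, E. Seiler, \emph{Gauge field theories on a lattice}, Ann. Phys. 110 (1978) 440.
\bibitem[Sei82]{Sei82} E. Seiler, \emph{Gauge Theories as a Problem of Constructive Quantum Field Theory and Statistical Mechanics}, Lecture Notes in Physics 159, Springer, 1982.
\bibitem[She26]{She26} H. Shen, \emph{Anisotropic lattice Yang--Mills: mass gap at semi-strong couplings}, arXiv:2611.39042.
\bibitem[Tan79]{Tan79} H. Tanaka, \emph{Stochastic differential equations with reflecting boundary condition in convex regions}, Hiroshima Math. J. 9 (1979) 163.
\bibitem[Wol89]{Wol89} U. Wolff, \emph{Collective Monte Carlo updating for spin systems}, Phys. Rev. Lett. 62 (1989) 361.
\end{thebibliography}

\end{document}
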